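\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Dissipation scale and growth of Sobolev norms for stationary solutions of the two-dimensional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes equations on the square torus with viscosity $\nu$ and a smooth white-in-time force of size $\sqrt\nu$. The force is assumed to act mostly on the four gravest modes, and to act on at least one pair of sufficiently high modes. We prove that the mean square of the $H^m$-norm of a stationary vorticity is $\nu^{-m(1+o(1))}$ as $\nu\to0$ and then $m\to\infty$. It follows that the dissipation scale is $\nu^{1/2}$. The proof uses the fluctuation-dissipation balance of the Euler conservation laws to produce large cellular flows with a probability bounded below \textit{uniformly} in $\nu$. Near the saddle of such a flow, a solution cannot stay smooth under all small changes of the force.
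\end{abstract}

\section{Introduction}

\subsection*{The problem and statement of the main result}

The randomly forced Navier--Stokes equations
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega+\sqrt\nu\,\partial_t\zeta,\qquad u=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
are the basic model of stationary two-dimensional turbulence \cite{KS12,KS17}. The vorticity $\omega$ has mean zero on $\T^2=\R^2/(2\pi\mathbb Z)^2$, and $\zeta=\sum_{k\ne0}\lambda_k\beta_k(t)e_k(x)$, where $\{e_k\}$ is the real Fourier basis and the $\beta_k$ are independent standard Brownian motions. We always assume that $A_m=\sum|k|^{2m}\lambda_k^2$ is finite for every $m$. The factor $\sqrt\nu$ is a normalization \cite{Kuk04}. It gives, for every stationary solution,
\begin{equation}\label{bal}
\E\|\omega\|_1^2=A_0/2 .
\end{equation}

We ask how the higher Sobolev norms behave as $\nu\to0$, that is, how far the nonlinearity carries a smooth force along the spectrum. Following \cite{BK21,Kuk21}, we say that the \textit{dissipation scale} is $\nu^{s_*}$, where $s_*$ is the infimum of the $s>0$ such that, for every $p$,
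\[
\E\ip{\omega}{e_k}^2\le C_p|k|^{-p}\qquad\text{for all small $\nu$ and all }|k|\ge\nu^{-s}.
\]

For the Burgers equation, Sobolev norms and the dissipation scale are known sharply \cite{BK21}. For a damped and driven Schr\"odinger equation, proposed as a model of \eqref{NS}, Huang and Kuksin \cite{HK20} placed the space scale between $\nu^{1/2}$ and $\nu^{1/35}$. For \eqref{NS} itself the known estimates bound Sobolev norms from above \cite{BKL00,KS12,KS17}. Glatt-Holtz, \v Sver\'ak and Vicol \cite{GSV15} proved a uniform $L^\infty$ bound and discussed, heuristically, the escape of enstrophy to high frequencies. The inviscid limit has been analysed further for passive scalars \cite{BCG16} and for finite-dimensional models \cite{SW26}. Small-scale creation is known for the Euler equations \cite{Den09,Zla15,JYZ25,AS26}, but those results concern prescribed or Baire-generic data and do not apply to stationary measures. To our knowledge it was not known, for any smooth force, that some Sobolev norm of the stationary solutions of \eqref{NS} is unbounded as $\nu\to0$.

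For the Benjamin--Ono equation with the same damping and scaling of the force, Sy \cite{Sy18} proved that \textit{all} Sobolev norms are bounded uniformly in $\nu$. His idea is to write the It\^o balance for a whole family of conservation laws. The Hamiltonian part drops out of each balance, and the remaining relations, which do not contain $\nu$, can be used one after another. We apply this idea to the conservation laws of the Euler equations. They do not control higher derivatives, but they do control the shape of the flow, and this leads to the opposite conclusion.

Let $\Pi$ be the projection onto $H_1=\operatorname{span}\{e_k:|k|=1\}$, and write
\begin{equation}\label{dec}
\omega=E+w,\qquad E=\Pi\omega=a\cos(x_1-\alpha_1)+b\cos(x_2-\alpha_2),\quad a,b\ge0 .
\end{equation}
Multiplying $\omega$, $t^{-1}$, $\nu$ and all the $\lambda_k$ by the same constant preserves \eqref{NS}. We may therefore assume $\sum_{|k|=1}\lambda_k^2=1$, and we put $A_\perp=\sum_{|k|>1}\lambda_k^2$. The balance relations give the following preliminary result.

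\begin{lem}\label{key}
Suppose that $\lambda_k\ne0$ for $|k|=1$. There are $\delta_0\in(0,1]$ and $C_0\ge2$, depending only on these four coefficients, with the following property. If $A_\perp\le\delta_0$, then for each $\eta>0$ there is $C_\eta$ such that, for $R\ge C_\eta$ and $\nu\le1/C_\eta$, every stationary solution satisfies with probability at least $\exp(-C_\eta R^2)$
\begin{equation}\label{good}
\Big|\frac{a(t)}R-1\Big|+\Big|\frac{b(t)}R-1\Big|\le\eta,\quad \|w(t)\|\le C_0,\quad \int_{-|t|}^{|t|}\|w\|_1^2\le C_0^2|t|\qquad\text{for all }|t|\le\nu^{-1/2}.
\end{equation}
\end{lem}

Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $k_0$ such that the following holds. Assume that
\begin{itemize}
\item[\rm(H1)] $\lambda_k\neq0$ for $|k|=1$, and $A_\perp\le\delta_0$;
\item[\rm(H2)] $\lambda_k\lambda_{-k}\ne0$ for at least one $k$ with $|k|\ge k_0$.
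\end{itemize}
Then for every $\eps>0$ there is $C_\eps$ such that all stationary solutions of \eqref{NS} have these properties.
\begin{enumerate}
\item For every integer $m\ge2$ and all $\nu\le\nu(\eps,m)$,
\[
\nu^{-(1-\eps)m+C_\eps}\le\E\|\omega\|_m^2\le\nu^{-m-\eps}.
\]
\item For every $p$ and all $\nu\le\nu(\eps,p)$,
\[
\sum_{|k|>\nu^{-1/2+\eps}}\E\ip\omega{e_k}^2\ge\nu^{C_\eps},\qquad \sum_{|k|>\nu^{-1/2-\eps}}\E\ip\omega{e_k}^2\le\nu^p .
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Under {\rm(H1)} and {\rm(H2)}, the dissipation scale is $\nu^{1/2}$, and $\E\|\omega\|_m^2$ grows at least like a power of $1/\nu$ for every large $m$.
\end{cor}

The hypotheses allow forces with six modes as well as forces with all modes. The part of the force outside $H_1$ may be as weak as we like, but it cannot be absent: if $A_\perp=0$, then $w=0$ by \eqref{Dbal} below, and all Sobolev norms are bounded.

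We use Lemma \ref{key} with $R$ of order $\sqrt{\log(1/\nu)}$. The probability is then a power of $\nu$, and $R$ compensates for the logarithmic failure of the embedding of $H^1$ in $L^\infty$. We show that, on this event, some particle stays near a saddle of $E$ and feels an almost constant strain. If the solution and a few of its perturbations had no frequencies near $\nu^{-1/2}$, the direct effect of the force at this particle would have to be cancelled by a displacement of the saddle. A mode of $H_1$ and a high mode cannot both satisfy this cancellation.

Several ingredients are borrowed. Cellular flows are singled out by energy, enstrophy and a quartic Casimir in \cite{WS99,Elg23}, and a slowly drifting saddle is followed in \cite{JYZ25}. The amplification of short waves at hyperbolic points goes back to \cite{FV91}. The upper bounds combine the Casimir balances of \cite{KP05} with the classical smallest-scale argument \cite{HKR90}.

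The result has limits. The lower bounds come from events of probability $\nu^C$, so they describe moments and not typical realizations, and they give no growth for small $m$. The smallness of $A_\perp$ serves only to keep the flow away from shear flows, which have no saddle. We do not know how to remove this assumption, or how to treat non-square rectangular tori, whose first eigenfunctions are shear flows.

\subsection*{Notation}
The measure on $\T^2$ has mass one. We write $\|\cdot\|$ for the $L^2$-norm, $\|\cdot\|_m$ for the homogeneous Sobolev norms and $\|\cdot\|_\infty$ for the supremum norm. For each pair $\pm k$, the functions $e_k,e_{-k}$ are $\sqrt2\cos(k\cdot x)$ and $\sqrt2\sin(k\cdot x)$. We set
\[
K=\nabla^\perp\Delta^{-1},\qquad B(f,g)=Kf\cdot\nabla g,\qquad L=\log(1/\nu).
\]
Constants implied by $\lesssim$ and $O(\cdot)$ never depend on $\nu$.

\subsection*{Some stochastic results}
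For fixed $\nu$, equation \eqref{NS} has stationary solutions, which we regard as defined for $t\in\R$. They are continuous in every $H^m$, and the supremum of $\|\omega\|_m$ over a bounded time interval has moments of all orders \cite[Chapter 2]{KS12}. This justifies our uses of It\^o's formula.

We also use Girsanov's theorem. Let $f=\sum f_ke_k$ be a progressively measurable finite combination of forced modes, with $\sum\lambda_k^{-2}\int f_k^2\le H$ for a constant $H$. Then there is a probability $\Q$, with the same law of the initial datum, under which $\zeta-\int f$ has the law of $\zeta$. Its density has second moment at most $e^H$, so that
\begin{equation}\label{gir}
\Q(\Gamma)^2\le e^H\,\Pp(\Gamma)\qquad\text{for every event }\Gamma .
\end{equation}

\section{Deterministic estimates}

\subsection*{Conservation laws}
The Euler equations preserve the energy and all the integrals $\int F(\omega)$. We use two combinations of them. The first is
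\[
D(\omega)=\ip{\Lambda\omega}\omega,\qquad \Lambda=1+\Delta^{-1}.
\]
The kernel of $\Lambda$ is $H_1$, and $\frac12\|w\|^2\le D(\omega)\le\|w\|^2$. We have
\begin{equation}\label{alg}
\ip{\Lambda f}{B(f,f)}=0\ \text{ for all }f,\qquad B(f,f)=0\ \text{ for }f\in H_1 .
\end{equation}

The second one detects the amplitudes in \eqref{dec}. On $H_1$ put $I=a^2+b^2=2\|E\|^2$ and
\[
\theta(E)=4^{-4}a^2b^2(6-I)_+^4 .
\]
This is a compactly supported $C^3$ function with values in $[0,1]$. Its only critical points with $\theta>0$ are those where $a=b=1$, and there $\theta=1$. Take $F\in C_c^\infty(\R)$ with $F(s)=s^4$ for $|s|\le4$. Since $a^2b^2=\frac43\int E^4-2\|E\|^4$, the conservation law
\[
\Theta(\omega)=4^{-4}\Big(\frac43\int F(\omega)-2\|\omega\|^4\Big)\big(6-2\|\omega\|^2\big)_+^4
\]
coincides with $\theta$ on $H_1$, and it vanishes for $\|\omega\|^2\ge3$. The maps $\Theta$, $\Theta'$ and $\Theta''(\cdot\,;e_k,e_k)$ are bounded and Lipschitz on $L^2$, uniformly in $k$. The gradient $\Theta'(\omega)$ is a combination of $\omega$ and $F'(\omega)$ with bounded coefficients, so an integration by parts gives
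\begin{equation}\label{visc}
|\ip{\Theta'(\omega)}{\Delta w}|\lesssim\|w\|_1+\|w\|_1^2 .
\end{equation}
The functional $(6-2\|\omega\|^2)_+^4$ has the same boundedness and Lipschitz properties, and also satisfies \eqref{visc}.

\subsection*{Solutions near a cellular flow}
Fix $\eps\in(0,\frac18)$, an integer $J\ge3/\eps$, a vector $k\in\mathbb Z^2\setminus\{0\}$ and an integer $m\ge J+4$. Set
\[
N=\nu^{-1/2+2\eps},\qquad\rho=\nu^{1/2-\eps},\qquad T=8L .
\]
Let $\Omega$ and $z$ be smooth in $x$, continuous in $t\in[-2T,2T]$, of mean zero, and such that
\begin{equation}\label{h0}
\partial_t(\Omega-z)+U\cdot\nabla\Omega=\kappa\Delta\Omega,\qquad U=K\Omega,\qquad0<\kappa\le\nu,\qquad\|z(t)\|_{C^m}\le\nu^{1/2}L .
\end{equation}
Write $\Omega=E+W$ as in \eqref{dec} and put $h(t)=\|W(t)\|_1$. Assume that
\begin{equation}\label{h1}
|a-1|+|b-1|\le\eta,\qquad\|W\|\le\frac\eta{\sqrt L},\qquad\int_{-|t|}^{|t|}h^2\le\frac{\eta^2|t|}L\qquad\text{for }|t|\le2T .
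\end{equation}
Let $\mathcal F$ consist of $e_k$, $e_{-k}$ and the four basis functions of $H_1$. For $\varphi\in\mathcal F$, let $\Omega^\varphi$ solve the equation in \eqref{h0} on $[0,T]$ with the additional force $\nu^2\varphi$, and with $\Omega^\varphi(0)=\Omega(0)$.

\begin{prop}\label{det}
There is an absolute constant $k_0$ with the following property. If $|k|\ge k_0$, there is $\eta=\eta(J,k)>0$ such that, for all sufficiently small $\nu$, \eqref{h0} and \eqref{h1} are incompatible with
\begin{equation}\label{h2}
\sup_{|t|\le2T}\|\Omega(t)\|_m\le\nu^2N^m,\qquad\max_{\varphi\in\mathcal F}\sup_{0\le t\le T}\|\Omega^\varphi(t)\|_m\le\nu^2N^m .
\end{equation}
\end{prop}

In the rest of this section we assume \eqref{h0}--\eqref{h2}, and $\nu$ is small in terms of all the other parameters.

\subsection*{Estimates}
By \eqref{h1},
\begin{equation}\label{hint}
\int_{-2T}^{2T}h^2\le16\eta^2,\qquad\int_0^t\sqrt L\,h\le\eta t\quad(t\ge0).
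\end{equation}
Interpolation and Agmon's inequality $\|f\|_\infty^2\lesssim\|f\|\|f\|_2$ give, for $2\le i\le J+2$,
\begin{equation}\label{int}
\|\Omega\|_i+\|\nabla^iU\|_\infty\lesssim_i(1+h)N^{i-1},\qquad\|\nabla^i\Omega\|_\infty\lesssim_iN^{i+1}.
\end{equation}
With $\cS=e^{\nu^6\Delta}$, the Cauchy--Schwarz inequality for Fourier series gives the Brezis--Gallouet bounds \cite{BG80}
\begin{equation}\label{BG}
\|K\cS f\|_\infty\lesssim\sqrt L\|f\|,\qquad\|K(1-\cS)f\|_\infty\lesssim\nu^3\|f\|_1 .
\end{equation}
In particular $\|KW\|_\infty\lesssim\eta$ and $\|\nabla U\|_\infty\lesssim\sqrt L(1+h)$.

We next choose a particle. By \eqref{alg} and \eqref{h1}, the phases $\alpha(t)$ of $\Pi(\Omega-z)$ satisfy $|\alpha'|\lesssim\eta$. For $a=b=1$, the points $\alpha+(\pi,0)$ and $\alpha+(0,\pi)$ are saddles of the cellular flow, with eigenvalues $\pm1$. Their stable directions are the two diagonals. Let $x_*(t)$ be one of them, chosen so that its stable unit vector $\mathbf n$ satisfies $|k\cdot\mathbf n|\ge|k|/\sqrt2$.

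For the rest of this section and in the appendix, components and derivatives refer to orthonormal coordinates $y=(y_1,y_2)$ along the unstable and the stable direction. With $S=\operatorname{diag}(1,-1)$,
\[
U(t,x_*+y)-x_*'=Sy+O(\eta+|y|^3)\qquad\text{for }|y|\le1 .
\]
For a large absolute constant $C$ and small $\eta$, particles can therefore leave the moving square $\max|y_i|\le C\eta$ only through the sides $y_1=\pm C\eta$, which they cross transversally. Consider the particles that lie on the segment $y_2=0$ of this square at time $-2T$. Those that first leave through the left side, and those that first leave through the right side, form two disjoint nonempty open subsets of the segment. Hence some trajectory $X_t$ of $U$ never leaves:
\begin{equation}\label{traj}
|X_t-x_*(t)|\lesssim\eta,\qquad|X_t-X_0|\lesssim\eta(1+|t|)\qquad(|t|\le2T).
\end{equation}

The bounds \eqref{hint} and \eqref{BG} allow short bursts of $\nabla KW$, and such bursts could exchange the stable and unstable directions. The next lemma, proved in the appendix, excludes them along $X_t$.

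\begin{lem}\label{strain}
For every $\sigma>0$, if $\eta\le\eta(\sigma)$, then $\displaystyle\int_t^{t+1}|\nabla U(s,X_s)-S|\,ds\le\sigma$ for all $|t|\le T$.
\end{lem}

For $\varphi\in\mathcal F$ put $\xi=\nu^{-2}(\Omega^\varphi-\Omega)$ and $v=K\xi$. Then $\|\xi\|_m\le2N^m$, and
\begin{equation}\label{xi}
\partial_t\xi+U\cdot\nabla\xi=\kappa\Delta\xi+\varphi-v\cdot\nabla\Omega-\nu^2v\cdot\nabla\xi,\qquad\xi(0)=0 .
\end{equation}

\begin{lem}\label{resp}
There is an absolute constant $C_*$ such that, for small $\eta$ and $0\le t\le T$,
\[
\|\xi\|+\|v\|_\infty\le C_*e^{t/8},\qquad\text{and}\qquad\|v-tK\varphi\|_\infty\le C_*\eta e^{t/8}\quad\text{if }\varphi\in H_1 .
\]
\end{lem}

\begin{proof}
All implied constants in this proof are absolute. We work on the largest interval $[0,T']\subset[0,T]$ on which $\|\xi\|\le\nu^{-1/2}$. There $\|\xi\|_1\lesssim\nu^{-1/2}N$ by interpolation, so \eqref{BG} gives $\nu^2\|B(\xi,\xi)\|\le\nu^{1/2}$.

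Let $\chi(0)=0$, $\|\chi\|_1\lesssim\nu^{-1}$ and $\partial_t\chi+B(\Omega,\chi)+B(\chi,\Omega)=\kappa\Delta\chi+g$. Polarizing the first identity in \eqref{alg}, we get
\[
-\ip{\Lambda\chi}{B(\Omega,\chi)+B(\chi,\Omega)}=\ip{\Lambda\Omega}{B(\chi,\chi)}=-\ip\chi{K\chi\cdot\nabla\Lambda W}.
\]
Together with \eqref{BG} and the second identity in \eqref{alg}, this yields
\[
\frac d{dt}D(\chi)\lesssim h(\sqrt L\|\chi\|+\nu^2)\|\chi\|+\|g\|\|\chi\|,\qquad\Big\|\frac d{dt}\Pi\chi\Big\|\lesssim D(\chi)^{1/2}+\eta\|\chi\|+\|g\| .
\]
For $0<\mu<1$, the quantity $Y=(D(\chi)+\mu^2\|\Pi\chi\|^2)^{1/2}$ thus satisfies
\[
Y'\lesssim(\mu+\eta+\mu^{-2}\sqrt L\,h)Y+\mu^{-1}(\|g\|+\nu^2h).
\]
Choose $\mu$ small and then $\eta$ small. By \eqref{hint} and Gronwall's lemma,
\begin{equation}\label{lin}
\|\chi(t)\|\lesssim e^{t/32}\int_0^t(\|g\|+\nu^2h).
\end{equation}
For $\chi=\xi$ we have $\|g\|\le2$. Hence $\|\xi\|\lesssim e^{t/24}\le\nu^{-1/3}$, and $T'=T$. If $\varphi\in H_1$, take $\chi=\xi-t\varphi$. By \eqref{alg},
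\[
g=-t\big(B(W,\varphi)+B(\varphi,W)+\kappa\varphi\big)-\nu^2B(\xi,\xi),\qquad\|g\|\lesssim th+(1+t)\nu^{1/2}.
\]
Then \eqref{lin} and \eqref{hint} give $\|\chi\|\lesssim\eta L^{-1/2}e^{t/8}$, and the second claim follows from \eqref{BG}.

It remains to bound $\|v\|_\infty$. Write $\xi=\xi^1+\xi^2$, where $\xi^i(0)=0$ and $(\partial_t+U\cdot\nabla-\kappa\Delta)\xi^i=g^i$, with $g^1=\varphi-v\cdot\nabla E$ and $g^2=-v\cdot\nabla W-\nu^2v\cdot\nabla\xi$. Since $\|v\|_{L^4}\lesssim\|\xi\|$, we have
\[
\|\xi^1\|_{L^4}\lesssim e^{t/16},\qquad\|\xi^2\|\le\int_0^th\|v\|_\infty+\nu^{1/2}t .
\]
Now $v=K\cS\xi^1+K\cS\xi^2+K(1-\cS)\xi$, and $K\cS$ maps $L^4$ to $L^\infty$ uniformly in $\nu$. So $\|v(t)\|_\infty\lesssim e^{t/16}+\int_0^t\sqrt L\,h\|v\|_\infty$, and we conclude by Gronwall's lemma and \eqref{hint}.
\end{proof}

By interpolation, Lemma \ref{resp} implies, for $0\le i\le J+2$,
\begin{equation}\label{int2}
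\|\nabla^iv\|_\infty\lesssim_iN^ie^{t/8},\qquad\|\nabla^i\xi\|_\infty\lesssim_iN^{i+1}e^{t/8}.
\end{equation}

\subsection*{Proof of Proposition \ref{det}}
We take $k_0=4C_*+2$. Implied constants may now depend on $J$ and $k$. The number $\sigma$ will be small in terms of $J$ and $k$, and $\eta\le\sigma$ is small enough for Lemmas \ref{strain} and \ref{resp}. Quantities that tend to zero with $\nu$ are bounded by $\sigma$.

\paragraph{1. Taylor polynomials along the trajectory.}
Let $\mathcal P$ be the space of polynomials in $y$ of degree at most $J$, modulo constants. The norm $|\cdot|$ on $\mathcal P$ is the sum of the absolute values of the coefficients. For a function $f(t,x)$, let $\cJ f(t)\in\mathcal P$ be the Taylor polynomial of $y\mapsto f(t,X_t+\rho y)$.

Suppose that $\partial_tf+U\cdot\nabla f=\kappa\Delta f+g$. In the variable $y$, the viscosity is $\kappa\rho^{-2}\le\nu^{2\eps}$ and the velocity is $\rho^{-1}(U(X_t+\rho y)-U(X_t))$. This field vanishes at $y=0$, and its linear part is $\nabla U(X_t)y$. By \eqref{int} and $\rho N=\nu^\eps$, its other Taylor coefficients of degree at most $J$ are $O(\nu^\eps(1+h))$. Therefore
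\begin{equation}\label{jet}
(\cJ f)'=(\cA+\cR(t))\cJ f+\cJ g+O\Big(\sum_{i=J+1}^{J+2}\rho^i\|\nabla^if\|_\infty\Big),\qquad\cA=-y_1\partial_1+y_2\partial_2,
\end{equation}
and $\int_t^{t+1}\|\cR\|\lesssim\sigma$ by Lemma \ref{strain}. Since $\eps J\ge3$, the last term in \eqref{jet} is $O(\nu^2)$ for $f=\Omega-z$ and $O(\nu^2e^{t/8})$ for $f=\xi$.

The monomial $y_1^iy_2^j$ is an eigenvector of $\cA$ with eigenvalue $j-i$. Let $\pi_+,\pi_0,\pi_-$ be the projections on the positive, zero and negative eigenvalues. If $Z'=(\cA+\cR)Z+q$ on $[0,T]$, then
\begin{align}
(1-\pi_+)Z(t)&=e^{t\cA}(1-\pi_+)Z(0)+\int_0^te^{(t-s)\cA}(1-\pi_+)(\cR Z+q)\,ds,\nonumber\\
\pi_+Z(t)&=e^{(t-T)\cA}\pi_+Z(T)-\int_t^Te^{(t-s)\cA}\pi_+(\cR Z+q)\,ds .\label{back}
\end{align}
For $t\ge0$ we have $\|e^{t\cA}(1-\pi_+)\|\le1$ and $\|e^{-t\cA}\pi_+\|\le e^{-t}$. Let $\vartheta\in\{\frac14,\frac12\}$ and $[Z]_\vartheta=\sup_{[0,T]}e^{-\vartheta t}|Z(t)|$. In this norm the integrals containing $\cR$ are $O(\sigma[Z]_\vartheta)$. Absorbing them, we obtain
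\begin{equation}\label{dich}
\big[Z-e^{t\cA}(1-\pi_+)Z(0)\big]_\vartheta\lesssim\sigma|Z(0)|+\int_0^Te^{-\vartheta t}|q|\,dt+e^{-\vartheta T}|Z(T)| .
\end{equation}

\paragraph{2. The vorticity.}
Put $G=|\cJ\Omega(0)|+\rho^2$ and $P=\pi_0\cJ\Omega(0)$, so that $P$ is a polynomial in $y_1y_2$. Take $f=\Omega-z$, for which $g=\kappa\Delta z-U\cdot\nabla z$. By \eqref{h0}, \eqref{int} and \eqref{BG},
\[
|\cJ z|+|\cJ g|\lesssim\rho\nu^{1/2}L^{3/2}(1+h)=o(\rho^2)(1+h),\qquad|\cJ z|=o(\rho^2).
\]
Moreover $e^{-T/4}|\cJ\Omega(\pm T)|\lesssim\nu^2N=o(\rho^2)$. Thus \eqref{dich} with $\vartheta=\frac14$, evaluated at $t=0$, gives $|\pi_+\cJ\Omega(0)|\lesssim\sigma G$. Reversing time in the ordinary differential equation \eqref{jet} on $[-T,0]$ gives in the same way $|\pi_-\cJ\Omega(0)|\lesssim\sigma G$. Using \eqref{dich} once more, we find
\begin{equation}\label{P}
|\cJ\Omega(t)-P|\lesssim\sigma Ge^{t/4}\quad(0\le t\le T),\qquad G\le|P|+\rho^2+O(\sigma G).
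\end{equation}

\paragraph{3. The response to the force.}
Take $f=\xi$. By \eqref{int} and \eqref{int2},
\[
\cJ(v\cdot\nabla\Omega)=\rho^{-1}v(t,X_t)\cdot\nabla_y\cJ\Omega+O\big(\rho^{-1}e^{t/8}(\nu^\eps|\cJ\Omega|+\nu^2)\big),\qquad\nu^2|\cJ(v\cdot\nabla\xi)|\lesssim\nu e^{t/4}.
\]
Also $\cJ\varphi=\rho\nabla\varphi(X_t)\cdot y+O(\rho^2)$. Since $G\ge\rho^2$, equations \eqref{xi}, \eqref{jet} and \eqref{P} show that $Z=\cJ\xi$ satisfies $Z(0)=0$ and $Z'=(\cA+\cR)Z+q$, with
\[
q=\rho\nabla\varphi(X_t)\cdot y-\rho^{-1}v(t,X_t)\cdot\nabla_yP+O\big(\sigma\rho^{-1}Ge^{3t/8}\big).
\]
We have $e^{-T/2}|Z(T)|\lesssim\nu^3N=o(\rho)$, so \eqref{dich} gives $[Z]_{1/2}\lesssim G/\rho$. Then \eqref{back} at $t=0$ gives
\[
\int_0^Te^{-t\cA}\pi_+q\,dt=O(\sigma G/\rho).
\]
The polynomials $y_2$ and $\partial_1P$ lie in the eigenspace of $\cA$ for the eigenvalue $1$, while $y_1$ and $\partial_2P$ lie in the one for $-1$. Using \eqref{traj} to replace $\partial_2\varphi(X_t)$ by $\partial_2\varphi(X_0)$, we arrive at
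\begin{equation}\label{star}
\Big(\int_0^Te^{-t}v_1(t,X_t)\,dt\Big)\,\partial_1P=\rho^2\,\partial_2\varphi(X_0)\,y_2+O(\sigma G)\qquad\text{for every }\varphi\in\mathcal F .
\end{equation}

\paragraph{4. Two incompatible choices of $\varphi$.}
Since $\sum_{|l|=1}(\partial_2e_l)^2=2$, some $\varphi\in\mathcal F\cap H_1$ has $|\partial_2\varphi(X_0)|\ge1/\sqrt2$. For this function $K\varphi=-\nabla^\perp\varphi$, whose first component is $\pm\partial_2\varphi$. By Lemma \ref{resp} and \eqref{traj}, the integral in \eqref{star} equals $\pm\partial_2\varphi(X_0)+O(\sigma)$. Hence $|\partial_1P|\le\rho^2+O(\sigma G)$. As $|P|\le|\partial_1P|$, \eqref{P} gives, for small $\sigma$,
\[
G\le3\rho^2,\qquad|\partial_1P|\le2\rho^2 .
\]
Next, $(\partial_2e_k)^2+(\partial_2e_{-k})^2=2(k\cdot\mathbf n)^2\ge|k|^2$. So one of the functions $\varphi=e_{\pm k}$ has $|\partial_2\varphi(X_0)|\ge|k|/\sqrt2$. For this function the integral in \eqref{star} is at most $\frac87C_*$ in absolute value, by Lemma \ref{resp}. We obtain $|k|/\sqrt2\le\frac{16}7C_*+O(\sigma)$. For small $\sigma$ this contradicts $|k|\ge4C_*+2$. \qed

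\section{Stationary solutions of the viscous problem}

\subsection*{Upper bounds}
Only the smoothness of the force is used in the next lemma.

\begin{lem}\label{upper}
Let $m\ge2$ and $p\ge1$ be integers and let $\eps>0$. For small $\nu$, every stationary solution satisfies
\[
\E\|\omega\|_m^{2p}\le\nu^{-mp-\eps},\qquad\E\sup_{|t|\le L}\|\omega(t)\|_m^2\le\nu^{-3}\big(1+\E\|\omega\|_m^2\big).
\]
\end{lem}

\begin{proof}
For even $q$, the balance of the conservation law $\int\omega^q$ reads
\[
\E\int\omega^{q-2}|\nabla\omega|^2=\frac12\,\E\int\omega^{q-2}\sum_k\lambda_k^2e_k^2 .
\]
For $\omega$ of mean zero we have $\int\omega^q\lesssim_q\int\omega^{q-2}|\nabla\omega|^2$. (Otherwise, by compactness, $|\omega_n|^{q/2-1}\omega_n$ would tend in $L^2$ to a nonzero constant along a sequence of mean-zero $\omega_n$.) By induction on $q$, all moments of $Y=1+\|\omega\|_{L^q}$ are bounded uniformly in $\nu$.

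Put $Z=\|\omega\|_m$ and $\delta=2/(q+2)$, with $q$ large. The standard energy estimate for the Euler nonlinearity and interpolation give
\[
|\ip{B(\omega,\omega)}\omega_{H^m}|\lesssim\|\nabla u\|_\infty Z^2,\qquad\|\nabla u\|_\infty\lesssim YZ^\delta,\qquad\|\omega\|_{m+1}^2\ge Z^{2+2/m}Y^{-2/m}.
\]
Let $n=2p+2/m$ and $M=\E[Z^nY^{-2/m}]$. By H\"older's inequality, $\E[YZ^s]\lesssim M^{s/n}$ for $0\le s<n$. The stationary balance of $Z^{2p}$ therefore gives
\[
M\lesssim\nu^{-1}\E[YZ^{2p+\delta}]+\E Z^{2p-2}\lesssim\nu^{-1}M^{(2p+\delta)/n}+M^{(2p-2)/n}.
\]
Thus $\E Z^{2p}\lesssim M^{2p/n}\lesssim\nu^{-2p/(2/m-\delta)}$, which proves the first bound.

By It\^o's formula and the Burkholder inequality,
\[
\E\sup_{|t|\le L}Z^2\lesssim L\big(1+\E Z^2+\E[\|\nabla u\|_\infty Z^2]\big).
\]
Since $\|\nabla u\|_\infty\lesssim\|\omega\|_2$, the first bound shows that $\Pp(\|\nabla u\|_\infty>\nu^{-2})$ is smaller than any power of $\nu$. It also shows that this event contributes $O(1)$ to the last expectation. The second bound follows.
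\end{proof}

\subsection*{Proof of Lemma \ref{key}}
We use the slow time $\tau=\nu t$, in which
\begin{equation}\label{slow}
d\omega=\big(\Delta\omega-\nu^{-1}B(\omega,\omega)\big)d\tau+d\zeta .
\end{equation}
The term containing $\nu$ disappears from the It\^o formula for every conservation law. In particular, with $\omega_k=\ip\omega{e_k}$,
\[
dD(\omega)=\Big(\sum_k(1-|k|^{-2})\lambda_k^2-2\sum_k(|k|^2-1)\omega_k^2\Big)d\tau+2\ip{\Lambda\omega}{d\zeta}.
\]
The first sum is at most $A_\perp$, and twice the second is at least $\|w\|_1^2\ge D(\omega)$. Stationarity gives $\E\|w\|_1^2\le A_\perp$. The formula for $dD$ is unchanged if a drift with values in $H_1$ is added to \eqref{slow} for $\tau\ge0$. With or without such a drift, we thus have
\begin{equation}\label{Dbal}
\E D(\omega(\tau))\le A_\perp,\qquad\E\int_\tau^{\tau+1}\|w\|_1^2\le2A_\perp\qquad(\tau\ge0).
\end{equation}

\paragraph{1. The flow is not always close to a shear flow.}
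We claim that there is $c_0>0$ such that $\E\theta(E)\ge c_0$ for all $\nu$, provided $A_\perp$ is small enough. If not, there is a sequence of forces, viscosities and stationary solutions, with the four coefficients of $H_1$ fixed, along which $A_\perp\to0$ and $\E\theta(E)\to0$. By \eqref{bal}, the laws of $E$ converge along a subsequence to a probability $\mathfrak m$ on $H_1$ with $\int I\,d\mathfrak m\le2$. Moreover $\theta=0$ almost everywhere for $\mathfrak m$.

Let $\cL=-E\cdot\nabla+\frac12\sum_{|k|=1}\lambda_k^2\partial_{e_k}^2$ on $H_1$. By \eqref{visc} and the Lipschitz properties of $\Theta$, the stationary balance of $\Theta$ reads $\E\cL\theta(E)=O(A_\perp^{1/2})$. Hence $\int\cL\theta\,d\mathfrak m=0$, and in the same way $\int\cL(6-I)_+^4\,d\mathfrak m=0$.

At a zero of $\theta$ the function has a minimum, so $\cL\theta\ge0$ there. The inequality is strict if $ab=0$ and $0<I<6$. Therefore $\mathfrak m(0<I<6)=0$. The function $\cL(6-I)_+^4$ is negative at the origin and vanishes for $I\ge6$, so $\mathfrak m(I=0)=0$ as well. Thus $I\ge6$ almost everywhere, which contradicts $\int I\,d\mathfrak m\le2$.

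\paragraph{2. Raising the amplitude.}
Let $\gamma\ge1$, $R\ge\gamma^2$, $\tau_1=\gamma^{-1}\log R$ and $r(\tau)=\min(e^{\gamma\tau},R)$. A tilde denotes division by $r$. On $[0,\tau_1+3]$ consider the $H_1$-valued drift
\[
f=r\Big((1+r'/r)\,\tilde E\,\mathbf 1_{\{\|\tilde E\|^2\le3\}}+\gamma\nabla\theta(\tilde E)\Big).
\]
We have $\int\|f\|^2\lesssim\gamma^2R^2$. Let $\Q$ be the measure in \eqref{gir}, under which $\omega$ solves \eqref{slow} with the additional drift $f$. Wherever $\Theta'(\tilde\omega)\ne0$, the drift of $\tilde\omega$, apart from the Euler term, is $\Delta\tilde w-(r'/r)\tilde w+\gamma\nabla\theta(\tilde E)$. By \eqref{visc}, under $\Q$,
\begin{equation}\label{Th}
d\Theta(\tilde\omega)=\big(\gamma\|\nabla\theta(\tilde E)\|^2+\mathrm{Err}\big)d\tau+r^{-1}\ip{\Theta'(\tilde\omega)}{d\zeta},\qquad|\mathrm{Err}|\lesssim\frac{\gamma\|w\|+\|w\|_1}r+\frac{1+\|w\|_1^2}{r^2},
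\end{equation}
where $\zeta$ now denotes the $\Q$-Wiener process. By \eqref{Dbal},
\[
\E_\Q\int_0^{\tau_1+3}|\mathrm{Err}|\,d\tau\lesssim A_\perp^{1/2}+\frac1\gamma+\frac\gamma R .
\]
Recall that $\Theta$ is bounded and that $|\Theta(\tilde\omega)-\theta(\tilde E)|\lesssim\|w\|/r$. Fix $\delta_0$ small in terms of $c_0$. For large $\gamma$, Step 1 and \eqref{Th} give
\[
\E_\Q\theta(\tilde E(\tau))\ge\frac{c_0}2\quad(\tau_1\le\tau\le\tau_1+3),\qquad\E_\Q\int_{\tau_1}^{\tau_1+3}\|\nabla\theta(\tilde E)\|^2d\tau\lesssim\frac1\gamma .
\]
Choose $\eta'>0$ so that $\theta\ge1-2\eta'$ implies $|a-1|+|b-1|\le\eta$. On the compact set $\{c_0/8\le\theta\le1-\eta'\}$, the norm of $\nabla\theta$ is bounded away from zero. Let $\bar\Q$ be the product of $\Q$ and Lebesgue measure on $[\tau_1+1,\tau_1+2]$. If $\gamma$ is large in terms of $\eta$, it follows that
\[
\bar\Q\big(\theta(\tilde E(\tau))>1-\eta'\big)\ge c_0/4 .
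\]

\paragraph{3. Choice of the time window.}
From this set we remove the pairs (sample, $\tau$) for which one of the following holds:
\begin{itemize}
\item[(i)] $D(\omega(\tau))>C_0^2/4$, or $\int_{\tau-s}^{\tau+s}\|w\|_1^2>C_0^2s$ for some $s\in(0,1]$;
\item[(ii)] on $[\tau-\sqrt\nu,\tau+\sqrt\nu]$, the oscillation of $D(\omega)$ exceeds $1$, or that of $\Theta(\tilde\omega)$ exceeds $\eta'/2$.
\end{itemize}
By \eqref{Dbal} and the Hardy--Littlewood maximal inequality, (i) has $\bar\Q$-measure $O(C_0^{-2})$. For (ii), we use the formulas for $dD$ and $d\Theta$, the bounds \eqref{Dbal} and Doob's inequality. The $\bar\Q$-expectation of each oscillation is $O(\gamma\sqrt\nu+\nu^{1/4})$. Choosing $C_0$ large in terms of $c_0$, and $\nu$ small, we keep a set of $\bar\Q$-measure at least $c_0/8$.

On this set, throughout $[\tau-\sqrt\nu,\tau+\sqrt\nu]$, we have $\|w\|\le C_0$ and, if $R$ is large, $\theta(E/R)\ge1-2\eta'$. So \eqref{good} holds with the origin of time moved to $t=\tau/\nu$. Under $\Pp$ the probability of this event does not depend on $\tau$. By \eqref{gir} it is at least $(c_0/8)^2\exp(-C\gamma^2R^2)$. \qed

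\section{The dissipation scale}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound in part 1 is contained in Lemma \ref{upper}. For the lower bound, fix $\eps\in(0,\frac18)$ and $J=\lceil3/\eps\rceil$, take $k$ from (H2), and take $\eta$ from Proposition \ref{det}. None of these depends on $m$. Let $m\ge J+4$ and put
\[
R=\frac{C_0\sqrt L}\eta,\qquad\Omega(t)=\frac{\omega(t/R)}R,\qquad z(t)=\frac{\sqrt\nu\,\zeta(t/R)}R,\qquad\kappa=\frac\nu R .
\]
The equation in \eqref{h0} holds. By the Gaussian tail bound for $\zeta$, the bound on $z$ in \eqref{h0} fails with probability at most $e^{-cL^2}$, where $c=c(m)>0$. The event \eqref{good} implies \eqref{h1}. By Lemma \ref{key} its probability is at least $\nu^{C_1}$, where $C_1=C_\eta C_0^2\eta^{-2}$ is independent of $m$.

Let $\Gamma$ be the event that the first bound in \eqref{h2} fails. For $\varphi=e_l\in\mathcal F$, the solution $\Omega^\varphi$ is obtained by adding to $\beta_l$ the deterministic drift $R^2\nu^{3/2}/\lambda_l$ on $[0,T/R]$. Here $H=R^3T\nu^3/\lambda_l^2$ tends to zero with $\nu$. By \eqref{gir}, the bound on $\Omega^\varphi$ in \eqref{h2} fails with probability at most $(2\Pp(\Gamma))^{1/2}$. Proposition \ref{det} now gives
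\[
\nu^{C_1}\le e^{-cL^2}+\Pp(\Gamma)+6\big(2\Pp(\Gamma)\big)^{1/2}.
\]
Thus $\Pp(\Gamma)\ge\nu^{2C_1+1}$ for small $\nu$. Since $R\ge1$ and $2T/R\le L$,
\[
\E\sup_{|t|\le L}\|\omega(t)\|_m^2\ge\nu^{2C_1+5}N^{2m}.
\]
By Lemma \ref{upper} and \eqref{bal}, we conclude that
\[
\E\|\omega\|_m^2\ge\nu^{2C_1+9}N^{2m}=\nu^{-(1-4\eps)m+2C_1+9}.
\]
For $m<J+4$, the lower bound follows from \eqref{bal} after increasing the constant. Renaming $\eps$ proves part 1.

For part 2, use part 1 with $\eps/2$ to fix $m$ such that $\E\|\omega\|_m^2\ge\nu^{-(1-\eps)m}$ for small $\nu$. By \eqref{bal}, the modes $|k|\le\nu^{-1/2+\eps}$ contribute at most $\nu^{-(1-2\eps)m}$ to this quantity. The other modes therefore contribute at least $1$. By the Cauchy--Schwarz inequality,
\[
1\le\E\|\omega\|_{2m}^2\sum_{|k|>\nu^{-1/2+\eps}}\E\omega_k^2\le\nu^{-2m-1}\sum_{|k|>\nu^{-1/2+\eps}}\E\omega_k^2 .
\]
Finally, for every $m\ge2$, the sum over $|k|>\nu^{-1/2-\eps}$ is at most $\nu^{(1+2\eps)m}\E\|\omega\|_m^2\le\nu^{2\eps m-1}$.
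\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $s>\frac12$ and $|k|\ge\nu^{-s}$, then $\E\omega_k^2\lesssim_m|k|^{-2m}\nu^{-m-1}\le|k|^{-2m+(m+1)/s}$ for every $m\ge2$. So $s_*\le\frac12$. If $s_*<\frac12$, the first sum in part 2 would be smaller than every power of $\nu$ for small $\eps$, which is false. The last assertion follows from part 1.
\end{proof}

\section{Appendix}

\subsection*{Proof of Lemma \ref{strain}}
We argue by induction on the scale, from coarse to fine. All implied constants are absolute, and we may assume that $\sigma$ is small. Let $\psi\ge0$ be smooth and radial, with integral one and support in the unit disc of $\R^2$. Put $\psi_n=4^n\psi(2^n\cdot)$, $U_n=\psi_n*U$ and $n_*=\lfloor\log_2(1/\rho)\rfloor\le L$. The Cauchy--Schwarz inequality for Fourier series gives
\begin{equation}\label{moll}
\|U-U_n\|_\infty\lesssim2^{-n}\|\Omega\|_1\lesssim2^{-n}(1+h).
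\end{equation}

We shall prove, for a large integer $j_0$ and absolute constants $c,C_2>0$, that
\begin{equation}\label{ind}
|\nabla U_n(t,x)-S|\le s(t):=C_2\big(e^{-cj_0}+2^{j_0}\eta+j_0h(t)\big)
\end{equation}
whenever $j_0\le n\le n_*$, $|t|\le2T-n$ and $|x-X_t|\le2^{-n/2}$. We choose $j_0$ and then $\eta$ so that the integral of $s$ over any unit interval is at most $\sigma/2$. This is possible by \eqref{hint}. The lemma then follows from the case $n=n_*$, because $\|\nabla U-\nabla U_{n_*}\|_\infty\lesssim\nu^\eps(1+h)$ by \eqref{int}.

Fix $n,t,x$ as above, and assume \eqref{ind} at all lower levels. Write
\[
\nabla U_n=\nabla U_{j_0}+\sum_{j_0<j\le n}\nabla(U_j-U_{j-1}).
\]
By \eqref{h1} and \eqref{traj}, $|\nabla U_{j_0}(t,x)-S|\lesssim2^{-j_0/2}+2^{j_0}\eta$.

The function $\psi_j-\psi_{j-1}$ is radial with integral zero. It therefore equals $\Delta g_j$, where $g_j=g(2^j\cdot)$ and $g$ is smooth and supported in the disc of radius $2$. Thus $U_j-U_{j-1}=\nabla^\perp(g_j*\Omega)$. Each entry of $\nabla(U_j-U_{j-1})(t,x)$ has the form $\int\mathbf b\cdot\nabla\Omega(t)$, where the vector field $\mathbf b$ is supported in the disc $\mathfrak B$ of center $x$ and radius $2^{1-j}$, and
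\[
|\mathbf b|\lesssim2^j,\qquad|\nabla\mathbf b|\lesssim4^j .
\]
In particular each entry is $O(h(t)+2^{-j})$. We use this bound for $j\ge n-j_0$. For the remaining $j$ put $d=\min(j,n-j)>j_0$. It suffices to prove
\begin{equation}\label{gain}
\Big|\int\mathbf b\cdot\nabla\Omega(t)\Big|\lesssim e^{-c_1d/2}
\end{equation}
with an absolute $c_1>0$, since summation over $j$ then gives \eqref{ind}.

Let $\ell=j+\lceil d/4\rceil$ and $\tau=c_1d$, with $c_1$ small. For large $j_0$ we have $\tau\ge1$ and $n-\ell\ge\frac34d-1\ge\tau+1$. So \eqref{ind} is available at level $\ell$ for $|t'-t|\le\tau+1$. Follow the trajectories of $U_\ell$ that lie in $\mathfrak B$ at time $t$, forward and backward, over this time interval. As long as they stay within $2^{-\ell/2}$ of $X_{t'}$, Gronwall's lemma, \eqref{ind} and \eqref{moll} bound their distance to $X_{t'}$ by
\[
Ce^{2\tau}\big(2^{-n/2}+2^{-j}\big)\lesssim e^{2\tau}\,2^{-3d/8}\,2^{-\ell/2}.
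\]
For small $c_1$ and large $j_0$ this distance is less than $2^{-\ell/2}$. Hence $|\nabla U_\ell-S|\le s$ along all these trajectories.

Choose times $t_\pm$ with $\tau\le\pm(t_\pm-t)\le\tau+1$ and $h(t_\pm)\le1$. Let $\Phi_\pm$ be the flow of $U_\ell$ from time $t$ to time $t_\pm$. It preserves area, and $\|\nabla^2U_\ell\|\lesssim1+h$. The variational equations give
\[
\|D\Phi_\pm\|_{L^\infty(\mathfrak B)}+\|D^2\Phi_\pm\|_{L^2(\mathfrak B)}\lesssim e^{C\tau}.
\]
Define $V_1=(D\Phi_-)^{-1}(1,0)$ and $V_2=(D\Phi_+)^{-1}(0,1)$. Up to sign, each is the rotated gradient of a component of $\Phi_\mp$, so both are divergence free. Under the linearized flow, the slope $q$ of a vector with respect to the first axis satisfies $q'=-2q+O(s)(1+q^2)$. Backward in time the same holds for the second axis. Consequently, on $\mathfrak B$, the vector $V_i$ makes an angle $O(\sigma)$ with the $i$-th axis, and $|V_i|\gtrsim e^{\tau/2}$. We may thus write
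\[
\mathbf b=b_1V_1+b_2V_2,\qquad\|b_i\|_{L^2}\lesssim e^{-\tau/2},\qquad\|V_i\cdot\nabla b_i\|_{L^2}\lesssim e^{C\tau}2^j .
\]

Put $\bar\Omega=\Omega-z$. By \eqref{h0},
\[
(\partial_t+U_\ell\cdot\nabla)\bar\Omega=(U_\ell-U)\cdot\nabla\Omega+\kappa\Delta\Omega-U_\ell\cdot\nabla z .
\]
By \eqref{moll}, \eqref{int} and $2^{-\ell}\ge\rho\ge\nu N+\nu^{1/2}L$, the right-hand side is $O(2^{-\ell}(1+h)^2)$ in $L^2$. Using \eqref{hint}, we get $\bar\Omega(t)=\bar\Omega(t_+)\circ\Phi_+-r_+$ with $\|r_+\|\lesssim\tau2^{-\ell}$. Since $V_2\cdot\nabla(f\circ\Phi_+)=(\partial_2f)\circ\Phi_+$ and $V_2$ is divergence free,
\[
\int b_2V_2\cdot\nabla\bar\Omega(t)=\int b_2\,\big(\partial_2\bar\Omega(t_+)\big)\circ\Phi_++\int(V_2\cdot\nabla b_2)\,r_+=O\big(e^{-\tau/2}+e^{C\tau}2^{-d/4}\big).
\]
The term with $b_1V_1$ is treated in the same way, using $\Phi_-$. Finally $\int\mathbf b\cdot\nabla z=O(2^{-j})$. For small $c_1$ all these terms are $O(e^{-\tau/2})$, which proves \eqref{gain}. \qed

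\end{document}
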